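# Changing the addition in a triangulated category: Schwede's problems, realization functors and weight complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a triangulation of a Krull–Schmidt category survives a change in how isomorphisms between indecomposable objects are added or composed, provided the radical, the residue division rings and the suspension are preserved. For every odd prime $p$ this gives a triangulated category in which $p$ does not annihilate the cone $X/p$. We solve two open problems of Schwede and obtain odd-primary analogues of the Muro–Schwede–Strickland example. We also construct a bounded t-structure with no realization functor. The same example disproves Bondarko's conjecture on strong weight complex functors and Antieau's conjecture on the existence of enhancements.

## 1. Introduction

Throughout, "triangulated" includes the octahedral axiom. A triangulated category is *enhanceable* if it has a fully faithful exact functor to the homotopy category of a stable $\infty$-category. Algebraic and topological triangulated categories are enhanceable.

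### 1.1. Schwede's problems

Let $p$ be a prime, and write $X/p$ for a cone of $p\cdot 1_X$. We say that $p$ *kills* $Y$ if $p\cdot 1_Y=0$. Schwede posed the following problems [S1, Open problems 6 and 13].

1. For odd $p$, find a triangulated category and an object $X$ such that $p$ does not kill $X/p$, or prove that there is none.
2. For $p\ge5$, is there a triangulated category with a morphism $L\to X/p$ that has no extension $L/p\to X/p$ whose cone is killed by $p$?

Both concern his *$p$-order*. Every object has $p$-order $\ge0$. An object $Y$ has $p$-order $\ge m$ if every morphism $L\to Y$ extends to a morphism $L/p\to Y$ whose cone has $p$-order $\ge m-1$. Thus $Y$ has $p$-order $\ge1$ exactly when $p$ kills it. The $p$-order of the category is one more than the least $p$-order of an object $X/p$. It is infinite for algebraic categories, at least $p-1$ for topological ones, and exactly $p-1$ for the $p$-local stable homotopy category [S2, S3].

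The previously known non-enhanceable triangulated categories are:

- the 2-primary examples of Muro, Schwede and Strickland, such as free $\mathbb Z/4$-modules [MSS];
- the examples over fields of Rizzardo and Van den Bergh [RV];
- the examples over algebraically closed fields of Díaz Cabrera and Muro [DM], whose octahedral axiom was proved by He and Le [HL];
- Zhang's examples, in which every finitely generated thick subcategory is algebraic [Z].

None of them answers either problem. In the first three families an odd prime is zero or invertible, and in the last both problems reduce to an algebraic subcategory.

**Theorem A.** *For every prime $p$ there are triangulated categories with finite Hom groups of each of the following kinds.*

1. *For some object $X$, the cone $X/p$ is not killed by $p$. The $p$-order is $1$.*
2. *Every object $L/p$ is killed by $p$, but there is a morphism $X\to X/p$ none of whose extensions $X/p\to X/p$ has a cone killed by $p$. The $p$-order is $2$.*

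This solves both problems. In particular, for every odd $p$ the topological bound $p-1$ does not follow from Verdier's axioms.

### 1.2. Realization functors and weight complexes

A *realization functor* for a t-structure on $\mathcal T$ with heart $\mathcal H$ is an exact functor $D^b(\mathcal H)\to\mathcal T$ extending the inclusion of $\mathcal H$. The general constructions, from [BBD, 3.1.10] on, use extra structure, such as an f-category [Be, PV, Mo] or a Frobenius model [KV, LS]. To my knowledge it has been open whether such a functor always exists.

Bondarko conjectured that the weak weight complex functor of a weight structure always lifts to an exact functor with values in the homotopy category of the heart [Bo, Conjecture 3.3.3]. Such a lift is called a *strong weight complex functor*. For bounded weight structures it exists in the presence of a suitable f-category [Bo, Sn] or an $\infty$-categorical enhancement [So].

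Antieau conjectured that a small triangulated category with a bounded $n$-complicial t-structure has a unique $\infty$-categorical enhancement [An, §8]. A t-structure is *0-complicial* if every $Y\in\mathcal T^{\le0}$ receives a morphism from an object of the heart that is an epimorphism on $H^0$. Bounded t-structures on categories with several enhancements are known [An, RSV]. I know of no earlier example with no enhancement.

Let $\Lambda$ be the Auslander algebra of $K[x]/(x^2)$, where $K$ is a field. It has dimension $5$ and global dimension $2$.

**Theorem B.** *Let $K=\mathbb F_p$, or let $K=k(t_1,t_2)$ for an arbitrary field $k$. There is a small triangulated category $\mathcal T'$, with finite Hom groups in the first case and $k$-linear in the second, with the following properties.*

1. *It has a bounded 0-complicial t-structure with heart $\operatorname{mod}\Lambda$, and all canonical maps $\operatorname{Ext}^n_\Lambda(M,N)\to\mathcal T'(M,\Sigma^nN)$ are bijective. There is no realization functor.*
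2. *It has a bounded weight structure with heart $\operatorname{proj}\Lambda$. There is no strong weight complex functor.*
3. *It has a tilting object with endomorphism ring $\Lambda$, but it is not enhanceable. In particular it is not triangle equivalent to $D^b(\operatorname{mod}\Lambda)$.*

*For $K=\mathbb F_p$ there are continuum many pairwise inequivalent such categories that, in addition, admit no f-category.*

So Bondarko's conjecture and the existence part of Antieau's conjecture are false, even for categories linear over any prescribed field.

### 1.3. A finite example

The category of free $\mathbb Z/4$-modules admits no nonzero exact functor to or from a topological triangulated category [MSS]. We extend this phenomenon to odd primes.

**Theorem C.** *For every prime $p$ there is a finite ring $R$ of characteristic $p^2$ and a triangulation of $\operatorname{proj}R$ with the following property. If $\mathcal U$ is a triangulated category in which $p$ kills every $Y/p$, then all exact functors $\operatorname{proj}R\to\mathcal U$ and $\mathcal U\to\operatorname{proj}R$ are zero.*

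For odd $p$, every topological $\mathcal U$ satisfies this hypothesis [S1, Proposition 5].

### 1.4. The method

Liu and Zhu [LZ], unifying constructions of Iyama–Yoshino [IY] and Jørgensen [J], transport a triangulation to an ideal quotient $\mathcal T/[\mathcal D]$ although the quotient functor is not exact. They single out a class of triangles that survives the passage, and move every morphism into that class using trivial summands. They then verify each axiom by lifting its diagram to $\mathcal T$. The subcategory $\mathcal D$ need not be rigid: it suffices that it be functorially finite and stable under the Auslander–Reiten translate $\tau$.

Our construction resembles theirs. It also involves a non-rigid $\tau$-stable subcategory $\mathcal D$, but instead of deleting it we change the endomorphism rings of its indecomposable objects. The new category satisfies $\mathcal T'/[\mathcal D]=\mathcal T/[\mathcal D]$ as additive categories. The triangles that survive are those whose three maps are radical.

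The change uses connecting morphisms of Auslander–Reiten triangles. These were used to produce central elements in [Li, KY], and to perturb pretriangulations so that the octahedral axiom fails in [C+]. The model case is the resemblance between $\mathbb F_2[\varepsilon]/(\varepsilon^2)$ and $\mathbb Z/4$ in [MSS].

## 2. The transfer theorem

### 2.1. Twins

A *local category* is a small preadditive category $\mathcal C$ whose objects are pairwise non-isomorphic and have local endomorphism rings. Its non-invertible morphisms form an ideal $\mathfrak r$.

Let $\operatorname{Mat}\mathcal C$ be the additive category whose objects are finite lists of objects of $\mathcal C$ and whose morphisms are matrices. A matrix is *radical* if all its entries lie in $\mathfrak r$. We use two standard facts.

- A matrix is invertible if and only if it is invertible modulo $\mathfrak r$.
- After composing with isomorphisms on both sides, every matrix has the *normal form* $\operatorname{diag}(1_U,r)$ with $r$ radical. This follows by Gaussian elimination on invertible entries.

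Every essentially small Krull–Schmidt category is equivalent to some $\operatorname{Mat}\mathcal C$. An autoequivalence then corresponds, up to isomorphism, to an automorphism of $\mathcal C$ applied entrywise. We make these identifications without comment.

**Definition 2.1.** Two local categories $\mathcal C,\mathcal C'$ are *twins* if they have the same objects, morphism sets, identities and non-invertible morphisms, and:

- (a) a composite is the same in both if at least one factor lies in $\mathfrak r$;
- (b) a sum is the same in both if both terms lie in $\mathfrak r$;
- (c) the identity map on morphisms induces an isomorphism of preadditive categories $\mathcal C/\mathfrak r\cong\mathcal C'/\mathfrak r$.

Fix twins $\mathcal C,\mathcal C'$, and a bijection $\Sigma$ on objects and morphisms that is an additive automorphism of both. Put $\mathcal T=\operatorname{Mat}\mathcal C$ and $\mathcal T'=\operatorname{Mat}\mathcal C'$. These have the same objects and the same morphisms. The identity map between them need not be a functor, but (a)–(c) give:

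**(P1)** A product of two matrices, at least one of them radical, is the same in $\mathcal T$ and $\mathcal T'$. So are sums and negatives of radical matrices.

**(P2)** A matrix is invertible in $\mathcal T$ if and only if it is invertible in $\mathcal T'$.

### 2.2. Triangles

A *candidate* is a sequence
$$X^0\xrightarrow{d^0}X^1\xrightarrow{d^1}X^2\xrightarrow{d^2}\Sigma X^0$$
that extends to a complex by $X^{n+3}=\Sigma X^n$ and $d^{n+3}=\Sigma d^n$. Morphisms and homotopies of candidates are required to have the same periodicity. The cone of a morphism $\varphi:(X,d)\to(Y,e)$ is the candidate
$$\operatorname{Cone}(\varphi)^n=X^{n+1}\oplus Y^n,\qquad \partial=\begin{pmatrix}-d&0\\ \varphi&e\end{pmatrix}.$$
If $\varphi-\psi=eh+hd$, then $\left(\begin{smallmatrix}1&0\\h&1\end{smallmatrix}\right)$ is an isomorphism $\operatorname{Cone}(\varphi)\to\operatorname{Cone}(\psi)$.

By Neeman ([N1, Theorem 1.8] and [N2, Proposition 1.4.6]), a class $\Delta$ of candidates is a triangulation in Verdier's sense if and only if the following hold.

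- **(T1)** $\Delta$ is closed under isomorphism and contains $U\xrightarrow{1}U\to0\to\Sigma U$ for every $U$. Every morphism is the first map of a member of $\Delta$.
- **(T2)** $\Delta$ is closed under rotation in both directions.
- **(T3)** If $(X,d),(Y,e)\in\Delta$ and $\varphi^1d^0=e^0\varphi^0$, then there is $\varphi^2$ such that $\varphi$ is a morphism of candidates and $\operatorname{Cone}(\varphi)\in\Delta$.

A candidate is *trivial* if it is a finite direct sum of candidates of the forms
$$E_0=(U\xrightarrow{1}U\to0\to\Sigma U),\quad E_1=(0\to U\xrightarrow{1}U\to0),\quad E_2=(U\to0\to\Sigma U\xrightarrow{1}\Sigma U).$$
The identity of a trivial candidate is null-homotopic.

A candidate is *radical* if its three maps are radical. By (P1), the categories $\mathcal T$ and $\mathcal T'$ have the same radical candidates. Together with (P2) we also get:

**(P3)** A triple of matrices between radical candidates is a morphism, or an isomorphism, in $\mathcal T$ if and only if it is one in $\mathcal T'$.

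Let $\Delta$ be a triangulation of $(\mathcal T,\Sigma)$, and let $\Delta_{\rm rad}$ be the class of its radical members. Every member of $\Delta$ is isomorphic to $Z\oplus N$ with $Z\in\Delta_{\rm rad}$ and $N$ trivial. Indeed, if one of its maps is not radical, put that map in normal form. Since consecutive composites vanish, the identity block splits off a nonzero trivial candidate. Direct summands of distinguished triangles are distinguished [N2, Proposition 1.2.3], so induction on the number of indecomposable summands applies.

**Theorem 2.2.** *Let $\Delta'$ be the class of candidates in $\mathcal T'$ that are isomorphic in $\mathcal T'$ to $Z\oplus N$ with $Z\in\Delta_{\rm rad}$ and $N$ trivial. Then $\Delta'$ is a triangulation of $(\mathcal T',\Sigma)$. Moreover:*

1. *A radical morphism has the same cone, up to isomorphism, in $\mathcal T$ and in $\mathcal T'$.*
2. *Three objects $X^0,X^1,X^2$ are the terms of a member of $\Delta$ if and only if they are the terms of a member of $\Delta'$.*

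The proof rests on the following computation, which is valid in any additive category with an automorphism $\Sigma$.

**Lemma 2.3.** *Let $\varphi:(X,d)\to(Y,e)$ be a morphism of candidates with*
$$X^n=U^n\oplus A^n,\qquad Y^n=U^n\oplus B^n,\qquad \varphi^n=\operatorname{diag}(1,r^n),$$
*where the decompositions are $\Sigma$-periodic. Write $d=(d_{ij})$ and $e=(e_{ij})$ in blocks. Then $\operatorname{Cone}(\varphi)$ is isomorphic to the direct sum of a trivial candidate and the candidate*
$$W^n=A^{n+1}\oplus B^n,\qquad \partial_W=\begin{pmatrix}-d_{22}&d_{21}e_{12}\\ r&e_{22}\end{pmatrix}.\tag{2.1}$$

*Proof.* The equations $\varphi d=e\varphi$ and $d\circ d=0$ give
$$e_{11}=d_{11},\qquad e_{21}=rd_{21},\qquad d_{21}d_{11}=-d_{22}d_{21}.$$
We use coordinates $(u,a,y,b)$ on $U^{n+1}\oplus A^{n+1}\oplus U^n\oplus B^n$ as shorthand for block matrices. Then
$$\partial(u,a,y,b)=(-d_{11}u-d_{12}a,\ -d_{21}u-d_{22}a,\ u+e_{11}y+e_{12}b,\ ra+e_{21}y+e_{22}b).$$
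Keep $y$ and $b$, and replace $u$ and $a$ by
$$z=u+e_{11}y+e_{12}b,\qquad a'=a+d_{21}y.$$
This change of coordinates is invertible and $\Sigma$-periodic. In the new coordinates,
$$\partial(z,a',y,b)=(0,\ -d_{22}a'+d_{21}e_{12}b,\ z,\ ra'+e_{22}b).$$
The first entry vanishes because $\partial\circ\partial=0$. The second and fourth entries follow from the three relations above. The coordinates $(z,y)$ give a trivial candidate, and $(a',b)$ give $W$. ∎

*Proof of Theorem 2.2.*

**Step 1: (T1) and (T2).** The class $\Delta'$ is closed under isomorphisms and finite direct sums, and it contains the trivial candidates. Rotating a radical candidate gives the same result in both categories, by (P1). A rotation of a trivial candidate is isomorphic to a trivial one. This proves (T2).

Let $r$ be a radical morphism. Complete it to a member of $\Delta$, and choose an isomorphism in $\mathcal T$ from this triangle to some $Z\oplus N$ as above. The first map $r_1$ of $Z\oplus N$ satisfies $\beta r=r_1\alpha$ with $\alpha,\beta$ invertible, so $r_1$ is radical. By (P1) and (P2), the same equation holds in $\mathcal T'$ and $\alpha,\beta$ are invertible there. Hence $r$ is the first map of a member of $\Delta'$ with third term $Z^2\oplus N^2$. This gives assertion (1).

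Every morphism of $\mathcal T'$ is isomorphic to $1_U\oplus r$ with $r$ radical, so (T1) follows.

**Step 2: (T3) for radical triangles.** Let $X,Y\in\Delta_{\rm rad}$, and let $\varphi^1d^0=e^0\varphi^0$ in $\mathcal T'$.

First change $X^0,X^1,Y^0,Y^1$ by isomorphisms *of $\mathcal T'$* so that $\varphi^0$ and $\varphi^1$ are in normal form. The transported candidates are radical. By (P3) they are isomorphic to the original ones in $\mathcal T$ as well, so they still lie in $\Delta_{\rm rad}$.

By (P1), the equation $\varphi^1d^0=e^0\varphi^0$ also holds in $\mathcal T$. Use (T3) in $\mathcal T$ to choose $\varphi^2$ such that the cone of $\varphi$ in $\mathcal T$ lies in $\Delta$.

Next change $X^2$ and $Y^2$ by isomorphisms *of $\mathcal T$* so that $\varphi^2$ is in normal form. This leaves $\varphi^0$ and $\varphi^1$ alone. It replaces $X$ and $Y$ through isomorphisms of the form $(1,1,\gamma)$, and by (P3) these are also isomorphisms of candidates in $\mathcal T'$. It therefore suffices to treat the new candidates.

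Now all three components of $\varphi$ are in normal form. By (P3), $\varphi$ is a morphism in both categories, so we may apply Lemma 2.3 in each. All the blocks $d_{ij}$, $e_{ij}$ and $r$ are radical. By (P1), formula (2.1) defines *the same radical candidate* $W$ in both categories.

In $\mathcal T$, the candidate $W$ is a summand of a distinguished triangle, so $W\in\Delta_{\rm rad}$. In $\mathcal T'$, the cone of $\varphi$ is isomorphic to the sum of $W$ and a trivial candidate, so it lies in $\Delta'$.

**Step 3: (T3) in general.** Let $(Z,d)\in\Delta_{\rm rad}$. It has the following two exactness properties in $\mathcal T$, and hence in $\mathcal T'$ by (P1):

- if $bd^0=0$, then $b=cd^1$ for some $c$;
- if $d^0a=0$, then $\Sigma a=d^2c$ for some $c$.

Trivial candidates have these properties too.

We now work in $\mathcal T'$. Consider a commutative square on the first maps of $X\oplus N$ and $Y\oplus N'$, with $X,Y\in\Delta_{\rm rad}$ and $N,N'$ trivial. It decomposes into commutative squares $(a,b)$ between the summands. Complete the component $X\to Y$ to a morphism $\varphi$ as in Step 2.

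Every other component has some $E_i$ as its source or target. Write $d$ and $e$ for the differentials of its source and target. It extends to a morphism $(a,b,c)$ as follows.

| | $E_0$ | $E_1$ | $E_2$ |
|---|---|---|---|
| as source | $c=0$ | $c=e^1b$ | solve $e^2c=\Sigma a$ |
| as target | $c=0$ | solve $cd^1=b$ | $c=(\Sigma a)d^2$ |

The two equations can be solved by the exactness properties. All these components are null-homotopic, so the resulting morphism is homotopic to $\varphi\oplus0$. Its cone is isomorphic to the sum of $\operatorname{Cone}(\varphi)$ and a trivial candidate, and so lies in $\Delta'$. This proves (T3).

Finally, $\Delta$ and $\Delta'$ are the isomorphism closures of the same candidates $Z\oplus N$. By (P2), isomorphism of objects means the same in both categories. This proves assertion (2). ∎

## 3. Two constructions of twins

Let $\mathcal C$ be a $K$-linear local category with finite-dimensional Hom spaces and a $K$-linear automorphism $\Sigma$.

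**Definition 3.1.** A *socle datum* is a set $S$ of objects with $\Sigma S=S$, together with nonzero elements $s_X\in\mathfrak r(X,X)$ for $X\in S$, such that for all $X\in S$
$$\operatorname{End}(X)=K\cdot1\oplus\mathfrak r(X,X),\qquad \mathfrak r\circ s_X=0=s_X\circ\mathfrak r,\qquad \Sigma s_X=s_{\Sigma X}.$$

For $X\in S$ and $f\in\operatorname{End}(X)$, let $\bar f\in K$ be the residue of $f$. Then $fs_X=s_Xf=\bar f\,s_X$ and $\overline{\Sigma f}=\bar f$.

### 3.1. Changing the addition

Let $K=\mathbb F_p$. For $a\in\mathbb F_p$, let $[a]\in\mathbb Z/p^2$ be its multiplicative (Teichmüller) lift. Define $w(a,b)\in\mathbb F_p$ by
$$[a]+[b]=[a+b]+p\,w(a,b).$$
Then $w$ is symmetric, $w(a,0)=0$, and
$$w(a,b)+w(a+b,c)=w(b,c)+w(a,b+c),\qquad w(\lambda a,\lambda b)=\lambda w(a,b).\tag{3.1}$$

**Proposition 3.2.** *For $X\in S$ and $f,g\in\operatorname{End}(X)$, put*
$$f\boxplus g=f+g+w(\bar f,\bar g)\,s_X.$$
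*Leave all other sums and all composites unchanged. This defines a twin $\mathcal C'$ of $\mathcal C$, and $\Sigma$ is an additive automorphism of $\mathcal C'$. In $\mathcal C'$,*
$$p\cdot1_X=s_X\quad(X\in S),\qquad p\cdot1_X=0\quad(X\notin S).$$

*Proof.* The operation $\boxplus$ is commutative with neutral element $0$, and it is associative by (3.1). The negative of $f$ is $-f-w(\bar f,-\bar f)s_X$. Write $\boxplus$ also for the unchanged sums. Note that $f\boxplus g=f+g$ whenever $g\in\mathfrak r$.

We check that $h(f\boxplus g)=hf\boxplus hg$. If $h\in\mathfrak r$, both sides equal $hf+hg$, because $h$ annihilates the correction term and $hg\in\mathfrak r$. If $h$ is invertible, it is an endomorphism. There is then something to check only when $f,g,h\in\operatorname{End}(X)$ with $X\in S$. In that case the claim follows from $hs_X=\bar h s_X$ and the second identity of (3.1). The other distributive law is proved in the same way.

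So $\mathcal C'$ is preadditive. It has the same non-invertible morphisms as $\mathcal C$, with the same addition among them, so it is local. Conditions (a)–(c) and the compatibility with $\Sigma$ follow from the formula.

For $X\in S$, the map $[a]+pb\mapsto a1_X+bs_X$ is an additive map $\mathbb Z/p^2\to(\operatorname{End}(X),\boxplus)$. It sends $1$ to $1_X$ and $p$ to $s_X$. For $X\notin S$, the ring $\operatorname{End}(X)$ is unchanged. ∎

For example, this turns $\mathbb F_2[\varepsilon]/(\varepsilon^2)$ into $\mathbb Z/4$.

### 3.2. Changing the composition

Let $K=k(t_1,t_2)$, and put $\beta(a,b)=\dfrac{\partial a}{\partial t_1}\dfrac{\partial b}{\partial t_2}$.

**Proposition 3.3.** *For $X\in S$ and $f,g\in\operatorname{End}(X)$, put*
$$f*g=fg+\beta(\bar f,\bar g)\,s_X.$$
*Leave all other composites and all sums unchanged. This defines a $k$-linear twin $\mathcal C'$ of $\mathcal C$, and $\Sigma$ is a $k$-linear automorphism of $\mathcal C'$. For $X\in S$, the ring $\operatorname{End}_{\mathcal C'}(X)$ is not commutative.*

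*Proof.* The new composition is $k$-bilinear, has the same identities, and is unchanged if a factor lies in $\mathfrak r$.

If one of three composable morphisms $f,g,h$ lies in $\mathfrak r$, both bracketings of their product equal $fgh$. Otherwise they are automorphisms of a single object, which we may assume is in $S$. Associativity then reduces to
$$\beta(a,b)c+\beta(ab,c)=a\beta(b,c)+\beta(a,bc),$$
and this follows from the Leibniz rule.

For $X\in S$, the set $\mathfrak r(X,X)$ is still a nilpotent ideal with quotient $K$. Hence $\mathcal C'$ is local and is a twin of $\mathcal C$. Compatibility with $\Sigma$ follows from the formula. Finally, $t_1*t_2-t_2*t_1=s_X\ne0$. ∎

## 4. The main family and the proof of Theorem A

The algebra $\Lambda$ is the path algebra over $K$ of the quiver $1\rightleftarrows2$, modulo the path $2\to1\to2$. Put
$$\mathcal T=D^b(\operatorname{mod}\Lambda)=K^b(\operatorname{proj}\Lambda).$$
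This category is Hom-finite and Krull–Schmidt. Its Serre functor is the derived Nakayama functor $\nu$.

By Happel [Ha, §I.4], every indecomposable $X$ has an Auslander–Reiten triangle
$$\tau X\to E\to X\xrightarrow{\delta}\nu X,\qquad \tau=\Sigma^{-1}\nu.$$
Here $\delta\ne0$, and $\delta$ is annihilated on both sides by all non-invertible morphisms between indecomposable objects.

Let $P$ be the indecomposable projective module at vertex $1$. It is uniserial with composition factors $1,2,1$, and it is also the injective hull of its top. Thus $\nu P\cong P$ and $\operatorname{End}(P)=K[x]/(x^2)$. For $n\ge1$, let
$$X_n=(P\xrightarrow{x}P\xrightarrow{x}\cdots\xrightarrow{x}P),$$
placed in degrees $1-n,\dots,0$. So $X_1=P$, and $X_2$ is the cone of $x$.

**Lemma 4.1.**

1. *The ring $\operatorname{End}(X_n)$ is local with residue field $K$, and $\nu X_n\cong X_n$.*
2. *The largest $i$ with $\operatorname{Hom}(X_n,\Sigma^iX_n)\ne0$ is $n-1$.*
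3. *$\operatorname{End}(X_2)=K[s]/(s^2)$, where $s$ is $x$ in degree $0$ and zero in degree $-1$. The cone of $s$ is $X_3\oplus\Sigma X_1$.*

*Proof.* (1) The components of a chain endomorphism of $X_n$ are all congruent modulo $x$. Those of a null-homotopic endomorphism are multiples of $x$. This gives the first claim. The complex $\nu X_n$ has terms $P$ and differentials $\lambda x$ with $\lambda\in K^\times$, so it is isomorphic to $X_n$.

(2) For $i\ge n$, the two complexes have no nonzero terms in a common degree. For $i=n-1$, the identity of $P$ in degree $1-n$ is a chain map. It is not null-homotopic, because all differentials are multiples of $x$.

(3) The chain endomorphisms of $X_2$ form a space of dimension $3$, and the null-homotopic ones are the multiples of $(x,x)$. The cone of $s$ is
$$P\xrightarrow{\binom{-x}{0}}P\oplus P\xrightarrow{(x\ \ x)}P.$$
The automorphism $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ of the middle term leaves the first map unchanged and turns the second into $(x\ \ 0)$. ∎

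The objects $\Sigma^iX_n$ are pairwise non-isomorphic, since they are minimal complexes with different supports.

Let $s_n\in\operatorname{End}(X_n)$ be the morphism $\delta$ followed by an isomorphism $\nu X_n\cong X_n$. There is a nonzero non-invertible morphism from $X_n$ to an indecomposable object: use $x$ if $n=1$, and Lemma 4.1(2) otherwise. It annihilates $s_n$, so $s_n$ is not invertible. After rescaling we may assume $s_1=x$ and $s_2=s$.

For any set $I$ of positive integers, we therefore have a socle datum
$$S_I=\{\Sigma^iX_n: n\in I,\ i\in\mathbb Z\},\qquad s_{\Sigma^iX_n}=\Sigma^is_n.$$
Since $\tau X_n\cong\Sigma^{-1}X_n$, the subcategory $\operatorname{add}S_I$ is $\tau$-stable. It is the subcategory $\mathcal D$ of §1.4.

For $K=\mathbb F_p$, let $\mathcal T_I$ be the triangulated category given by Proposition 3.2 and Theorem 2.2. Its Hom groups are finite. An object of $\mathcal T_I$ is killed by $p$ if and only if it has no summand in $S_I$.

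*Proof of Theorem A.* (1) In $\mathcal T_{\{1,2\}}$ we have $p\cdot1_P=x$. Since $x$ is radical, Theorem 2.2(1) gives $P/p\cong X_2$. On this object, $p\cdot1_{X_2}=s\neq0$.

(2) We work in $\mathcal T_{\{2\}}$. If $L$ is indecomposable and not in $S_{\{2\}}$, then $L/p\cong L\oplus\Sigma L$. If $L=\Sigma^iX_2$, then $L/p\cong\Sigma^i(X_3\oplus\Sigma X_1)$, by Lemma 4.1(3) and Theorem 2.2(1). In both cases $p$ kills $L/p$. Taking direct sums, $p$ kills $L/p$ for every $L$. So the $p$-order is at least $2$.

Now $P/p=P\oplus\Sigma P$, and the structure map $P\to P/p$ is the inclusion. Let
$$f=\binom{x}{0}:P\to P\oplus\Sigma P.$$
There are no nonzero morphisms between $P$ and $\Sigma P$ in either direction. Hence every extension of $f$ to $P/p$ has the form $\operatorname{diag}(x,g)$. Its cone has the summand $X_2$, so it is not killed by $p$. Thus $P/p$ has $p$-order $1$, and the category has $p$-order $2$. ∎

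## 5. Proof of Theorem B

Fix $I$ with $1\notin I$ and $2\in I$. If $K=\mathbb F_p$, let $\mathcal T'=\mathcal T_I$. If $K=k(t_1,t_2)$, let $\mathcal T'$ be obtained from $S_I$ by Proposition 3.3 and Theorem 2.2.

In both cases $X_2$ is the cone of $x:P\to P$ in $\mathcal T'$, and
$$\operatorname{End}_{\mathcal T'}(X_2)\not\cong K[s]/(s^2)\quad\text{as rings}.\tag{5.1}$$
Indeed, the left side is $\mathbb Z/p^2$ in the first case and is not commutative in the second.

### 5.1. The structures

The axioms for a bounded t-structure, a bounded weight structure or a thick subcategory are conditions on classes of objects. They involve only shifts, direct summands, vanishing of Hom groups, and the existence of triangles with prescribed terms. By Theorem 2.2(2), they hold in $\mathcal T'$ exactly when they hold in $\mathcal T$. So $\mathcal T'$ inherits the standard t-structure and the standard weight structure, and $\Lambda$ generates it as a thick subcategory.

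Being 0-complicial is a condition of the same kind. It says that every $Y\in\mathcal T^{\le0}$ lies in a triangle $M\to Y\to Z\to\Sigma M$ with $M$ in the heart and $Z\in\mathcal T^{\le-1}$. In $\mathcal T$ one takes for $M$ the degree zero term of a projective resolution of $Y$. Hence the condition holds in $\mathcal T'$.

The objects with no summand in $S_I$ form the same full additive subcategory $\mathcal T_0$ in $\mathcal T$ and in $\mathcal T'$. A candidate in $\mathcal T_0$ lies in $\Delta$ if and only if it lies in $\Delta'$, because any decomposition of it as $Z\oplus N$ takes place inside $\mathcal T_0$.

For $n\ge2$, the complex $X_n$ has cohomology in at least two degrees. So all shifts of modules lie in $\mathcal T_0$. It follows that the two hearts are $\operatorname{mod}\Lambda$ and $\operatorname{proj}\Lambda$, and that $\Lambda$ is a tilting object of $\mathcal T'$ with endomorphism ring $\Lambda$.

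The canonical maps from Ext groups are defined by composing shifts of the connecting morphisms of short exact sequences. They are therefore the same as in $\mathcal T$, where they are bijective.

### 5.2. The obstruction

**Lemma 5.1.** *Let $F$ be an exact functor and $Q$ an object of its source. Suppose that*
$$\operatorname{Hom}(Q,\Sigma^iQ)=0=\operatorname{Hom}(FQ,\Sigma^iFQ)\quad\text{for } i\ne0,$$
*and that $\operatorname{End}(Q)\to\operatorname{End}(FQ)$ is bijective. Then for each $y\in\operatorname{End}(Q)$, the cones of $y$ and $Fy$ have isomorphic endomorphism rings.*

*Proof.* Let $C$ be a cone of $y$, so that $FC$ is a cone of $Fy$. By the five lemma, $F$ is bijective on $\operatorname{Hom}(Q,\Sigma^iC)$ for all $i$. By the five lemma again, it is bijective on $\operatorname{Hom}(C,C)$. ∎

**No realization functor.** A realization functor $\mathcal T\to\mathcal T'$ would satisfy the hypotheses of Lemma 5.1 with $Q=P$. Taking $y=x$ and using Lemma 4.1(3) contradicts (5.1).

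**No strong weight complex functor.** The weak weight complex functor takes values in the quotient $K_w$ of $K(\operatorname{proj}\Lambda)$ by the ideal of chain maps of the form $da+bd$. On the heart it is the inclusion in degree zero [Bo, §3], [Sn].

This ideal has square zero. Indeed, if $da+bd$ and $da'+b'd$ are chain maps, then $dad=dbd$ and $da'd=db'd$. Their composite is therefore $dh+hd$ with $h=bda'+ab'd$. Consequently, isomorphisms in $K_w$ lift to isomorphisms in $K(\operatorname{proj}\Lambda)$. The ideal also vanishes on complexes concentrated in degree zero.

An exact lift $F:\mathcal T'\to K(\operatorname{proj}\Lambda)$ would thus admit an isomorphism $FP\cong P$ under which it is the identity on $\operatorname{End}(P)$. Lemma 5.1 again contradicts (5.1). The sign convention for triangles in the target plays no role.

**No enhancement.** We use the following form of Morita theory [Lu, Theorem 7.1.2.1 and Remark 7.1.1.16]. Let $Q$ be an object of a stable $\infty$-category with $\operatorname{Hom}(Q,\Sigma^iQ)=0$ for $i\ne0$ in the homotopy category. Then the triangulated subcategory generated by $Q$ has a fully faithful exact functor to $D(\operatorname{End}Q)$. It sends $Q$ to the free module of rank one and induces the canonical isomorphism on endomorphisms.

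If $\mathcal T'$ were enhanceable, we could apply this to $Q=P$ and $A=\operatorname{End}(P)=K[x]/(x^2)$. We would get
$$\operatorname{End}_{\mathcal T'}(X_2)\cong\operatorname{End}_{D(A)}(A\xrightarrow{x}A)\cong K[s]/(s^2),$$
where the last step is the computation of Lemma 4.1(3). This contradicts (5.1).

### 5.3. The remaining claims for $K=\mathbb F_p$

**No f-category.** An f-category over $\mathcal T'$ provides the following data ([Be, Appendix], with proofs in [Sn]).

- A triangulated category $\mathcal F$ containing $\mathcal T'$ as a full triangulated subcategory.
- An exact autoequivalence $\sigma$ of $\mathcal F$ and a natural transformation $\alpha:1\to\sigma$. For $Y,Z\in\mathcal T'$ one has $\mathcal F(\sigma Y,Z)=0$ and $\mathcal F(Z,\sigma Y)\cong\mathcal T'(Z,Y)$.
- An exact functor $\omega:\mathcal F\to\mathcal T'$ that inverts $\alpha$ and restricts to the identity on $\mathcal T'$, up to isomorphism.

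Suppose these exist, and form a triangle
$$P\xrightarrow{\alpha x}\sigma P\xrightarrow{i}C\xrightarrow{q}\Sigma P.$$
Since $1\notin I$, the prime $p$ kills $P$ and $\sigma P$. Thus $p\cdot i=0$, and so $p\cdot1_C=gq$ for some $g:\Sigma P\to C$.

Next, $qgq=p\cdot q=0$, so $qg$ factors through $\Sigma\sigma P$. As $\mathcal F(\sigma P,P)=0$, we get $qg=0$. Hence $g$ factors through $i$. But $\mathcal F(\Sigma P,\sigma P)\cong\mathcal T'(\Sigma P,P)=0$, so $g=0$.

Thus $p$ kills $C$, and hence it kills $\omega C\cong X_2$. This contradicts $2\in I$.

**Continuum many examples.** By Lemma 4.1(2), we have $n\in I$ exactly when $\mathcal T_I$ has an indecomposable object $X$, not killed by $p$, with
$$\max\{i:\operatorname{Hom}(X,\Sigma^iX)\ne0\}=n-1.$$
So $I$ is determined by the triangle equivalence class of $\mathcal T_I$. This completes the proof of Theorem B. ∎

## 6. Proof of Theorem C

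Let $\mathcal E=D^b(\operatorname{mod}\mathbb F_pQ)$, where $Q$ is the quiver of type $D_4$ with all arrows pointing to the centre. Its Auslander–Reiten quiver is $\mathbb ZD_4$, and its indecomposable objects have endomorphism ring $\mathbb F_p$ [Ha, §I.5]. The indecomposable projective and injective modules satisfy $\tau^{-2}P_j\cong I_j$. Hence the Serre functor $\nu$ acts on objects as $\tau^{-2}$, and $\Sigma$ acts as $\tau^{-3}$.

Let $\mathcal O=\mathcal E/\nu$ be the orbit category, with
$$\mathcal O(X,Y)=\bigoplus_{i\in\mathbb Z}\mathcal E(X,\nu^iY).$$
The functor $\nu$ is a standard autoequivalence of the derived category of a hereditary algebra. Each $\nu$-orbit of indecomposables meets $\operatorname{mod}\mathbb F_pQ$ in a finite nonempty set. Under these conditions, Keller's theorem [Ke, §4] says that $\mathcal O$ is triangulated and the projection $\mathcal E\to\mathcal O$ is exact.

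For indecomposable $X$, the group $\mathcal E(X,\nu^iX)$ vanishes for $i<0$, since $\mathcal E$ is directed. By Serre duality it vanishes for $i>1$, and it is one-dimensional for $i=0,1$. So $\operatorname{End}_{\mathcal O}(X)\cong\mathbb F_p[s]/(s^2)$.

It follows that $\mathcal O$ is a Hom-finite Krull–Schmidt category. Its eight indecomposable objects are the vertices of $\mathbb ZD_4/\tau^2$, and $\Sigma$ permutes them in four orbits of length two.

### 6.1. A trace

Serre duality gives linear forms $\operatorname{Tr}_X$ on $\mathcal E(X,\nu X)$ such that
$$\operatorname{Tr}_X(gf)=\operatorname{Tr}_Y(\nu f\circ g)\qquad(f:X\to Y,\ g:Y\to\nu X),$$
and this pairing is perfect. Taking $g=1_{\nu X}$ shows that $\operatorname{Tr}$ is invariant under $\nu$.

Define the trace $\operatorname{tr}$ of an endomorphism in $\mathcal O$ to be $\operatorname{Tr}$ of its component with $i=1$. For $f:X\to\nu^iY$ and $g:Y\to\nu^{1-i}X$ we have
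$$\operatorname{Tr}_X(\nu^ig\circ f)=\operatorname{Tr}_{\nu^iY}(\nu f\circ\nu^ig)=\operatorname{Tr}_Y(\nu^{1-i}f\circ g).$$
Hence $\operatorname{tr}(gf)=\operatorname{tr}(fg)$ in $\mathcal O$, and this pairing is perfect.

### 6.2. A socle datum on all objects

Write $\mathcal O=\operatorname{Mat}\mathcal C$. Let $X\in\mathcal C$, and let $s$ span $\mathfrak r(X,X)$.

If $g:Y\to X$ lies in $\mathfrak r$, then $gf\in\mathbb F_ps$ for every $f:X\to Y$. So $\operatorname{tr}(sgf)=0$ for all $f$, and hence $sg=0$. In the same way, $\mathfrak r\circ s=0$. Perfectness of the pairing also gives $\operatorname{tr}(s)\ne0$.

We claim that
$$\operatorname{tr}(\Sigma s)=-\operatorname{tr}(s).\tag{6.1}$$
Choose a triangle $X\xrightarrow{s}X\xrightarrow{i}C\xrightarrow{q}\Sigma X$. Since $s^2=0$, there is $a:C\to X$ with $ai=s$. The pair $(1_X,a)$ extends to a morphism $(1_X,a,b)$ from the rotated triangle $(i,q,-\Sigma s)$ to $(s,i,q)$. So $bq=ia$ and $qb=-\Sigma s$. Therefore
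$$\operatorname{tr}(s)=\operatorname{tr}(ai)=\operatorname{tr}(ia)=\operatorname{tr}(bq)=\operatorname{tr}(qb)=-\operatorname{tr}(\Sigma s).$$

In $\mathcal C$ we have $\Sigma^2X=X$. By (6.1), applied twice, $\Sigma^2s$ is a multiple of $s$ with the same nonzero trace. So $\Sigma^2s=s$.

Choose one object $X$ in each $\Sigma$-orbit, choose $0\ne s_X\in\mathfrak r(X,X)$, and put $s_{\Sigma X}=\Sigma s_X$. Since the orbits have length two, this is a socle datum on *all* objects of $\mathcal C$.

Let $\mathcal O'$ be the triangulated category given by Proposition 3.2 and Theorem 2.2. Then $\mathcal O'\simeq\operatorname{proj}R$, where $R$ is the endomorphism ring of the sum of the eight indecomposables. This ring is finite of characteristic $p^2$. We need two properties of $\mathcal O'$.

**(i)** No nonzero object is killed by $p$. This holds because $p\cdot1_X=s_X\neq0$ for every indecomposable $X$.

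**(ii)** Every indecomposable object is a summand of some $X/p$. Indeed, for indecomposable $X$, Theorem 2.2(1) identifies $X/p$ with the cone of $s_X$ in $\mathcal O$. This cone is the image of $\Sigma E_X$, where $\tau X\to E_X\to X\to\nu X$ is the Auslander–Reiten triangle in $\mathcal E$. Every indecomposable occurs in some $\Sigma E_X$, since $\mathbb ZD_4$ has no isolated vertex.

### 6.3. Vanishing of exact functors

Let $\mathcal U$ be a triangulated category in which $p$ kills every $Y/p$.

Let $G:\mathcal U\to\mathcal O'$ be exact. Then $(GY)/p\cong G(Y/p)$ is killed by $p$, so it is zero by (i). Thus $p$ is invertible on $GY$. Since $p^2=0$ in $\mathcal O'$, we get $GY=0$.

Let $F:\mathcal O'\to\mathcal U$ be exact. Each $F(X/p)\cong(FX)/p$ is killed by $p$. By (ii), $p$ kills $FX$ for every indecomposable $X$. In other words, $F(s_X)=0$. So in the triangle
$$X\xrightarrow{s_X}X\xrightarrow{i_X}X/p\to\Sigma X,$$
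the morphism $F(i_X)$ is a monomorphism. On the other hand, $i_X$ is radical. Otherwise it would be a split monomorphism, contradicting $i_Xs_X=0$.

Suppose $F\ne0$. The ideal $\mathfrak r$ is nilpotent because $R$ is finite. So there is a largest $m\ge0$ with $F(\mathfrak r^m)\ne0$, where $\mathfrak r^0$ consists of all morphisms between indecomposables. Choose $f:Y\to X$ in $\mathfrak r^m$ with $Ff\ne0$. The entries of $i_Xf$ lie in $\mathfrak r^{m+1}$, so $F(i_X)\,Ff=0$. Since $F(i_X)$ is a monomorphism, $Ff=0$, a contradiction. ∎

## 7. What is not settled here

We have not determined all possible values of the $p$-order. Theorem A realizes $1$ and $2$ for every prime, alongside Schwede's values $p-1$ and $\infty$. Also, the $k$-linear categories of Theorem B built from $k(t_1,t_2)$ are not Hom-finite over $k$. Our Hom-finite examples are $\mathbb Z/p^2$-linear. We do not know whether Theorem B has an analogue that is Hom-finite over an algebraically closed field.

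## References

[An] B. Antieau, *On the uniqueness of infinity-categorical enhancements of triangulated categories*, arXiv:1812.01526.

[BBD] A. Beilinson, J. Bernstein, P. Deligne, *Faisceaux pervers*, Astérisque 100 (1982).

[Be] A. Beilinson, *On the derived category of perverse sheaves*, Lecture Notes in Math. 1289 (1987), 27–41.

[Bo] M. Bondarko, *Weight structures vs. t-structures; weight filtrations, spectral sequences, and complexes (for motives and in general)*, J. K-Theory 6 (2010), 387–504.

[C+] X.-W. Chen, S. O. Ivanov, J. Liu, X.-S. Lu, V. Sosnilo, C. Zhang, *Pretriangulated categories failing (TR4)*, arXiv:2608.09777.

[DM] J. Díaz Cabrera, F. Muro, *An exotic finite pretriangulated category over any algebraically closed field*, arXiv:2608.15203.

[Ha] D. Happel, *Triangulated categories in the representation theory of finite-dimensional algebras*, LMS Lecture Note Ser. 119, 1988.

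[HL] P. He, B. Le, *From pre-triangulation to triangulation: obstructions and exact lifting*, arXiv:2609.08684.

[IY] O. Iyama, Y. Yoshino, *Mutation in triangulated categories and rigid Cohen–Macaulay modules*, Invent. Math. 172 (2008), 117–168.

[J] P. Jørgensen, *Quotients of cluster categories*, Proc. Roy. Soc. Edinburgh Sect. A 140 (2010), 65–81.

[Ke] B. Keller, *On triangulated orbit categories*, Doc. Math. 10 (2005), 551–581.

[KV] B. Keller, D. Vossieck, *Sous les catégories dérivées*, C. R. Acad. Sci. Paris 305 (1987), 225–228.

[KY] H. Krause, Y. Ye, *On the centre of a triangulated category*, Proc. Edinb. Math. Soc. 54 (2011), 443–466.

[Li] M. Linckelmann, *On graded centres and block cohomology*, Proc. Edinb. Math. Soc. 52 (2009), 489–514.

[LS] J. C. Letz, J. Sauter, *Realization functors in algebraic triangulated categories*, arXiv:2412.07455.

[Lu] J. Lurie, *Higher Algebra*, 2017.

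[LZ] Y. Liu, B. Zhu, *Triangulated quotient categories*, Comm. Algebra 41 (2013), 3720–3738.

[Mo] G. C. Modoi, *Reasonable triangulated categories have filtered enhancements*, arXiv:1711.06331.

[MSS] F. Muro, S. Schwede, N. Strickland, *Triangulated categories without models*, Invent. Math. 170 (2007), 231–241.

[N1] A. Neeman, *Some new axioms for triangulated categories*, J. Algebra 139 (1991), 221–255.

[N2] A. Neeman, *Triangulated Categories*, Ann. of Math. Stud. 148, 2001.

[PV] C. Psaroudakis, J. Vitória, *Realisation functors in tilting theory*, arXiv:1511.02677.

[RSV] A. Rizzardo, J. Symons, M. Van den Bergh, *New examples of non-unique enhancements for triangulated categories*, arXiv:2603.25117.

[RV] A. Rizzardo, M. Van den Bergh, *A $k$-linear triangulated category without an enhancement*, Ann. of Math. 191 (2020), 393–437.

[S1] S. Schwede, *Algebraic versus topological triangulated categories*, LMS Lecture Note Ser. 375 (2010), 389–407. Numbering follows arXiv:0807.2592.

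[S2] S. Schwede, *The $n$-order of algebraic triangulated categories*, J. Topol. 6 (2013), 857–867.

[S3] S. Schwede, *The $p$-order of topological triangulated categories*, J. Topol. 6 (2013), 868–914.

[Sn] O. M. Schnürer, *Homotopy categories and idempotent completeness, weight structures and weight complex functors*, arXiv:1107.1227.

[So] V. Sosnilo, *Theorem of the heart in negative K-theory for weight structures*, Doc. Math. 24 (2019), 2137–2158.

[Z] C. Zhang, *A nontopological triangulated category which is $\theta$-dg enhanced*, arXiv:2610.25198.
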